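# Effective equidistribution of expanding horocycles in moduli spaces of translation surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that expanding horocycle arcs and circles equidistribute with a polynomial error term in every affine invariant submanifold. The only obstructions are the cusp, finitely many proper submanifolds, and explicit arithmetic loci of small complexity. It follows that counts of saddle connections and cylinders have a power-saving error term on every translation surface with algebraic periods, including the unfolding of every rational triangle.

## 1. Results

Let $G=\mathrm{SL}_2(\mathbb R)$, $a_t=\mathrm{diag}(e^t,e^{-t})$ and $u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}$, and let $o_\theta$ be rotation by $\theta$. Let $M$ be an affine invariant submanifold of a stratum of unit-area translation surfaces with labelled zeros, and let $\mu$ be its affine probability measure.

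### Previous work

Eskin, Mirzakhani and Mohammadi [EM, EMM] proved that the arcs $a_tu_{[0,1]}x$ equidistribute in $\overline{Gx}$ after averaging over $t$. Forni [F2] proved convergence outside a set of times of density zero, and conjectured that no times need be removed. This was known in special loci, for example by [BSW]. Solan [So] has announced a proof of the conjecture. His announcement states no rate, and I have not seen his argument.

Power-saving counting is known for almost every surface [NRW] and for special surfaces such as Veech surfaces. In homogeneous spaces, polynomial rates were obtained by Lindenstrauss, Mohammadi and Wang [LM, LMW] in three steps: a closing lemma, an increase of dimension, and a passage from large dimension to equidistribution. Sanchez [Sa] adapted the third step to moduli space and left the first two open. Rached [R] and Tang [T] have partial results in genus two. We carry out all three steps for every $M$.

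### Notation

Let $N_0$ be the set of self-intersection and orbifold points of $M$, and let $M^\circ=M\setminus N_0$. An *exceptional set* $N\supset N_0$ is the union of a finite list of proper affine invariant submanifolds. Its height $\mathrm{ht}_N\ge1$ is the sum of the Margulis functions of [EMM, Prop. 2.13] for the empty set and the members of the list. It is locally bounded on $M\setminus N$ and tends to infinity at $N$ and in the cusp. Put $\mathrm{ht}=\mathrm{ht}_{N_0}$.

Locally, $M^\circ$ is the area-one hypersurface in $\mathbb R^2\otimes V$, where $V$ is a flat subbundle of real relative cohomology. A bar denotes the image in absolute cohomology, and $V_0=\ker(V\to\bar V)$. The rank of $M$ is $\frac12\dim\bar V$. Write $V=E\oplus H$, where $E$ is the tautological plane and $H\supset V_0$ is its symplectic complement.

We use the norms of [AGY] and the norms they induce. For a function $f$ on $M^\circ$, $\|f\|$ is its supremum norm plus its Lipschitz constant in the resulting path metric.

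Define a flat bundle $W$ with a $G$-equivariant splitting $W=I\oplus I'$.

* In rank at least two, $W$ consists of the traceless self-adjoint endomorphisms of the symplectic space $\bar V$. The line $I_y$ is spanned by the traceless part $e_y$ of the projection onto $\bar E_y$. The bundle $I'$ is its complement for the trace form.
* In rank one, $W=V^*$, and $I$, $I'$ are the annihilators of $E$, $V_0$.

The cocycle on $I\cong\mathbb R$ or $V_0^*$ is trivial, and we give $I$ a constant norm.

The bundle $V$ is defined over a totally real number field [W, Fi]. So the sum $\mathcal B=\bigoplus_\iota W^\iota$ of the Galois conjugates of $W$ contains a flat lattice $\mathcal B_{\mathbb Z}$, formed by the integral points of $W$ embedded diagonally. Write $A=A^\parallel+A^\perp$, with $A^\parallel\in I$ and $A^\perp\in\mathcal B^\perp:=I'\oplus\bigoplus_{\iota\ne\mathrm{id}}W^\iota$. Put
$$\delta_Q(y)=\min\big(\{1\}\cup\{\|A^\perp\|_y:\ 0\ne A\in\mathcal B_{\mathbb Z},\ \|A^\parallel\|\le Q\}\big),\qquad \mathcal E_Q=\{\delta_Q=0\}.$$

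The set $\mathcal E_Q$ is $G$-invariant and closed in $M^\circ$, and is locally a finite union of proper subvarieties. For a stratum in genus two, $\bigcup_Q\mathcal E_Q$ consists of the eigenforms. For a stratum in higher genus it consists of the torus covers.

### Statements

**Theorem 1.** For every $M$ there are an exceptional set $N$ and constants $C,\kappa>0$ with the following property. If $Q\ge2$, $x\in M\setminus(N\cup\mathcal E_Q)$ and
$$t\ge C\log\frac{Q\,\mathrm{ht}_N(x)}{\delta_Q(x)},$$
then
$$\Big|\int_0^1f(a_tu_sx)\,ds-\int f\,d\mu\Big|\le C\|f\|\,Q^{-\kappa}.$$
The same holds for the circle averages $\frac1{2\pi}\int_0^{2\pi}f(a_to_\theta x)\,d\theta$.

The set $N$ and the constants come from a compactness argument and are not computed.

Let $\mathcal N(x,L)$ be the number of saddle connections, or of cylinders, of length at most $L$ on $x$.

**Corollary 2.** Let $x$ be any translation surface and $M=\overline{Gx}$.

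(a) The arcs and circles equidistribute to $\mu$, and $\mathcal N(x,L)\sim c_ML^2$.

(b) If the periods of $x$ are algebraic up to a common factor, there is $\kappa_x>0$ such that the error in equidistribution is $O_x(\|f\|e^{-\kappa_xt})$ and
$$\mathcal N(x,L)=c_ML^2+O_x(L^{2-\kappa_x}).$$
This applies to the unfolding of every rational triangle, and of every rational polygon with algebraic vertices.

**Corollary 3.** If an affine invariant submanifold $M'\subset M$ is not contained in $N\cup\mathcal E_Q$, then $|\mu_{M'}(f)-\mu(f)|\le C\|f\|Q^{-\kappa}$. In particular, the Teichmüller curves of discriminant $\mathsf D$ in $\mathcal H(2)$ equidistribute at rate $\mathsf D^{-\kappa/2}$.

Corollary 2(a) is essentially the result announced by Solan. To my knowledge Theorem 1 and Corollaries 2(b) and 3 are new.

**Method.** We study the entropy of the arc transverse to the $G$-orbits, as a function of time and scale. It is nondecreasing in time, so it becomes stationary in the distant past. Stationarity gives a closing lemma, and hence positive dimension. It also forces equality in several entropy inequalities, and then only full dimension is possible.

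Submodularity was used for projection estimates by He, Bénard–He and Lin; see [Li]. The martingale in Lemma 10 is modelled on Arıkan's polarization. The last step is a form of Venkatesh's argument, as in [LM, Sa].

## 2. Inputs

Write $\mathbb E_s$ for the average over $s\in[-2,2]$. Averages of $a_Tu_s$ and of $a_To_\theta$ are comparable, because $u_s$ is a bounded lower triangular matrix times a rotation.

**(I1)** [EMM, Props. 2.13, 2.16] There are countably many affine invariant submanifolds. We have $\mathrm{ht}_N(gy)\ll\|g\|^{O(1)}\mathrm{ht}_N(y)$. There is $b$ such that, for each $c>0$ and all large $T$,
$$\mathbb E_s\,\mathrm{ht}_N(a_Tu_sy)\le c\,\mathrm{ht}_N(y)+b\quad\text{for all }y.$$
Consequently $\mathrm{ht}_N\in L^1(\mu)$, and $\mathbb E_s\,\mathrm{ht}_N(a_Tu_sy)\ll1+e^{-c'T}\mathrm{ht}_N(y)$ for some $c'>0$.

**(I2)** [EMM, Thm. 2.11] Given $\varphi\in C_c(M)$ and $\epsilon>0$, there is $N$ such that $\frac1T\int_0^T\mathbb E_s\varphi(a_tu_sy)\,dt$ is within $\epsilon$ of $\mu(\varphi)$ for large $T$, uniformly on compact subsets of $M\setminus N$.

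**(I3)** [EFW, Thm. 1.2] The algebraic hull of the cocycle on $V=E\oplus H$ is
$$\mathbf L=G\times\big(\mathrm{Sp}(\bar H)\ltimes\mathrm{Hom}(\bar H,V_0)\big).$$
On a nontrivial conjugate $V^\iota$ it is $\mathrm{Sp}(\bar V^\iota)\ltimes\mathrm{Hom}(\bar V^\iota,V_0^\iota)$. Thus measurable equivariant subbundles of associated bundles come from invariant subspaces of these connected groups.

**(I4)** [AG] The representation $L^2_0(\mu)$ has a spectral gap. Hence $|\langle f\circ g,f\rangle|\ll\|f\|^2\|g\|^{-\kappa_0}$ for some $\kappa_0>0$ whenever $\mu(f)=0$.

**(I5)** [F1] The Lyapunov exponents on $\bar H$ are less than $1$.

An element $g$ distorts the norm on $V^\iota$ by at most $\|g\|$, and the metric on $M^\circ$ by at most $\|g\|^2$. A bundle associated with a representation of the hull is a subquotient of a sum of tensor bundles, so there the distortion is $\|g\|^{O(1)}$.

**Transversals.** For $y_0\in M^\circ$ and $\xi$ in a small ball of $\mathbb R^2\otimes H_{y_0}$, let $\phi(\xi)$ be $y_0+\xi$ rescaled to area one. For $\beta$ near $1\in G$, the map $(\beta,\xi)\mapsto\beta\phi(\xi)$ is a chart, which we call a *flow box*. In it $\mu$ has a smooth positive density.

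By (I1), every $y\in M^\circ$ is moved into a fixed compact subset of $M^\circ$ by an element of norm $\ll\mathrm{ht}(y)^{O(1)}$. So we can fix finitely many transversals such that every $y$ has the form
$$y=\gamma\phi(\xi),\qquad\|\gamma\|\ll\mathrm{ht}(y)^{O(1)},\tag{1}$$
with $\xi$ in the ball of half the radius. We fix continuous $\mathbf L$-frames on the flow boxes.

## 3. The cocycle

The next lemma is due to Avila and Viana for strata.

**Lemma 4.** The Lyapunov exponents on $\bar H$, and on $\bar V^\iota$ for $\iota\neq\mathrm{id}$, are simple. In particular they are nonzero.

*Proof.* Suppose an Oseledets space $\mathcal V$ has dimension at least two. It is a graded piece of the forward flag, so the lower triangular group $B^-$ acts on it. It is a graded piece of the backward flag, so $\{a_tu_s\}$ acts on it. The two actions of $a_t$ agree.

By amenability there is a $B^-$-invariant family of probability measures on $\mathbb P(\mathcal V)$. The cocycle on $\mathcal V$ has only one exponent. In that case Ledrappier's invariance principle [Le] says that an $a_t$-invariant family is also $u_s$-invariant. (Apply it to $a_{-1}$ and a monotone partition subordinate to horocycles, trivializing $\mathcal V$ along atoms by $u_s$.)

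Let $\mathbf Z\subset\mathrm{Sp}$ be the stabilizer of the Oseledets splitting. Its orbits on probability measures on $\mathbb P(\mathcal V)$ are locally closed, with algebraic stabilizers [Z, §3.2]. By ergodicity we can choose measurable frames in which the splitting and the measure are constant. The stabilizer $\mathbf Z'$ of the measure has smaller dimension than $\mathbf Z$, because $\mathbf Z$ acts on $\mathcal V$ through $\mathrm{GL}(\mathcal V)$ or $\mathrm{Sp}(\mathcal V)$.

Almost every $g$ lies in $B^-\{u_s\}$. So the cocycle matrix $B(g,y)$ almost surely lies in $\mathbf U^-\mathbf Z'\mathbf U^+$, where $\mathbf U^\pm$ are the unipotent radicals of the two flag stabilizers. This set has smaller dimension than $\mathrm{Sp}$. The Zariski closure $Y(y)$ of the essential image of $B(\cdot,y)$ is therefore proper, and $Y(y)=Y(gy)B(g,y)$. By (I3) its ideal is invariant under right translation by $\mathrm{Sp}$, which is absurd. ∎

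Let $\mathcal W$ be a bundle associated with a representation of one of the hulls, with top exponent $\lambda$. Call it *pure* if every nonzero invariant subspace also has top exponent $\lambda$. The next lemma is in the spirit of work of Chaika–Eskin and of Al-Saqban, Apisa, Erchenko, Khalil, Mirzadeh and Uyanik.

**Lemma 5.** Let $\mathcal W$ be pure and $\epsilon>0$. There are $N$ and $c>0$ such that, for every $y$, every unit $v\in\mathcal W_y$ and every $T\ge1$, the inequality
$$\big|\log\|gv\|-\lambda T\big|\le\epsilon T$$
holds:

* for $g=a_Tu_s$, $|s|\le1$, outside a set of $s$ of measure $\ll\mathrm{ht}_N(y)e^{-cT}$;
* for $\|g\|\le e^T$, outside a set of Haar measure $\ll\mathrm{ht}_N(y)e^{(2-c)T}$.

Without purity, the same holds for the upper bound on $\log\|gv\|$.

*Proof.* **Typical points.** Let $\Xi(y)\subset\mathcal W_y^*$ be the annihilator of the vectors with exponent less than $\lambda$. It is $B^-$-equivariant. For a subspace $Y\subset\mathcal W_y^*$, let $m_y(Y)$ be the measure of $\{\theta:\Xi(o_\theta y)\subset o_\theta Y\}$. Then $g\mapsto m_{gy}(gY)$ is a Poisson integral, so it has the mean value property.

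Consider the subspaces of least dimension with $m_y(Y)>0$. This dimension is almost everywhere constant. Distinct such subspaces define essentially disjoint events, so finitely many attain the largest mass $m(y)$.

The function $m$ satisfies the sub-mean inequality, and integrating against $\mu$ gives equality. Hence the finite set of maximizers is equivariant. The hull is connected, so each maximizer $Y$ is invariant. Its annihilator has top exponent less than $\lambda$, and so vanishes by purity.

Thus, for almost every $y$, every $v\neq0$ has exponent $\lambda$ in almost every direction. By compactness of the unit sphere, the measure of the $s$ for which $u_sv$ is within $\rho$ of the slow subspace tends to $0$ with $\rho$, uniformly in unit $v$. Put
$$\Delta_T(v,s)=\Big|\log\frac{\|a_Tu_sv\|}{\|v\|}-\lambda T\Big|,\qquad\varphi_T(y)=\sup_v\frac{\mathbb E_s\Delta_T(v,s)}T.$$
The functions $\varphi_T$ are continuous and uniformly bounded. By Oseledets' theorem and the above, $\mu(\varphi_T)\to0$.

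**All points.** Average the triangle inequality over a sliding time window of length $T$, and at time $t$ shift $s$ by amounts of order $e^{-2t}$. This gives
$$\varphi_{T'}(y)\le\frac1{T'}\int_0^{T'}\mathbb E_s\varphi_T(a_tu_sy)\,dt+O\Big(\frac1T+\frac T{T'}\Big).$$
By (I2) there is $N$ such that, on any compact subset of $M\setminus N$, we have $\varphi_{T'}\le\epsilon$ for large $T'$.

Put $Y=\exp(\beta(\Delta_{T'}/T'-2\epsilon))$ and $\vartheta=\beta\epsilon/4$. For a small $\beta$ independent of $T'$, we have $Y\le2$ everywhere, and $\mathbb E_sY\le1-2\vartheta$ wherever $\varphi_{T'}\le\epsilon$. Let $\Omega=1+\vartheta\,\mathrm{ht}_N/(2b)$. Choose $T'$ so that (I1) holds with $c=1/8$ and $\varphi_{T'}\le\epsilon$ on $\{\Omega\le9\}$. Both on this set and off it,
$$\mathbb E_s\big[Y\,\Omega(a_{T'}u_sy)\big]\le\mathbb E_sY+\vartheta+\tfrac14(\Omega(y)-1)\le(1-\vartheta)\Omega(y).$$

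Iterate with $j$ independent steps. Their product is $a_{jT'}u_s$, where the density of $s$ on $[-1,1]$ is at least $1/4$. Markov's inequality gives the first assertion, after renaming $\epsilon$. The second follows in Cartan coordinates.

Without purity, use positive parts in place of absolute values. Then $\mu(\varphi_T)\to0$ is immediate. ∎

By (I3) and Lemma 4, **$\mathcal B^\perp$ is a direct sum of pure bundles with positive top exponents.** In higher rank the summands are $\bar E\otimes\bar H$ and the primitive parts of $\Lambda^2\bar H$ and $\Lambda^2\bar V^\iota$, each irreducible or zero. In rank one they are $\bar V^*$ and the $(V^\iota)^*$, and every nonzero invariant subspace of $(V^\iota)^*$ contains $(\bar V^\iota)^*$.

## 4. Reduction to an entropy statement

From now on $x,t,Q,R$ depend on an index $n$, and limits in $n$ are taken along a nonprincipal ultrafilter. We assume
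$$R\to\infty,\qquad R=o(\log Q),\qquad\log\frac{Q\,\mathrm{ht}_N(x)}{\delta_Q(x)}=o(t)\ \text{ for every }N.\tag{2}$$

"W.h.p." means with probability tending to one. For variables taking $e^{O(R)}$ values, $\operatorname{Ent}$ is the limit of Shannon entropy divided by $R$. It is unaffected by events of probability $o(1)$ and by ambiguities of size $e^{o(R)}$. The word "determines" allows both.

For $\tau\in\mathbb Q$ put $T=t+\tau R$ and $X^\tau(s)=a_Tu_sx$. Cut $[0,1]$ into $\lceil e^{2T}\rceil$ equal *$T$-intervals*, and apply (1) at each left endpoint $s_0$. This gives
$$X^\tau=\gamma^\tau\phi^\tau(\xi^\tau).$$
On each $T$-interval, $\phi^\tau$ and $\xi^\tau$ are constant and $\gamma^\tau(s)=u_{e^{2T}(s-s_0)}\gamma^\tau(s_0)$.

In higher rank, $\bar\xi$ is the absolute part of $\xi$. In rank one we instead fix any sequence of unit functionals $\ell\in H^*$ and put $\bar\xi=\xi\ell\in\mathbb R^2$. Let $D=2\dim H$, let $D_1$ be the dimension of the range of $\bar\xi$, and let $D_2=D-D_1$.

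Let $[z]_r$ be the dyadic cube of side $\asymp e^{-rR}$ containing $z$. For $\mathbf r=(r_1,r_2)$ with $r_1\ge r_2\ge0$, put $[\xi]_{\mathbf r}=([\bar\xi]_{r_1},[\xi]_{r_2})$. Adding a scalar to $\mathbf r$ means adding it to both entries.

Call $S\subset[0,1]$ *large* if $|S|\ge e^{-o(R)}$. For $s$ uniform in $S$, define
$$F(\tau,\mathbf r)=\operatorname{Ent}[\xi^\tau]_{\mathbf r}.$$
This is Lipschitz in $\mathbf r$, with $0\le\partial_iF\le D_i$ and $F(\tau,0,0)=0$.

Call a large set $S$ *regular* if, for all $\tau$ and $N$:

* $\phi^\tau$ is constant on $S$;
* $\mathrm{ht}_N(X^\tau)\le e^{o(R)}$ on $S$, so that $\|\gamma^\tau\|\le e^{o(R)}$;
* all large subsets of $S$ have the same function $F$.

Every large set contains a regular one. The first two conditions follow from pigeonholing and (I1). For the third, take finitely many rational $(\tau,\mathbf r)$, discard cells of negligible total mass, and pigeonhole the dyadic size of the mass of the cell containing $s$. This bounds both the number of cells and their masses, which fixes the entropy of every large subset. Finally, let the finite list of conditions grow slowly with $n$.

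**Proposition 6.** Under (2), every regular set satisfies $F(\tau,r,r)=Dr$.

*Proof of Theorem 1, assuming Proposition 6.* Suppose the statement for arcs fails with $C=n$, $\kappa=1/n$ and the $n$-th of an increasing, exhausting sequence of exceptional sets. Put $R=n^{-1/2}\log Q$. Failure forces $Q\ge(n/2)^n$, so (2) holds. We obtain functions with $\|f\|\le1$ and $\mu(f)=0$ whose averages over the arcs have absolute value at least $e^{-o(R)}$.

Let $f_R(y)=\int_0^1f(a_Ru_sy)\,ds$. By (I4), $\|f_R\|_2\ll e^{-cR}$ for some $c>0$. The Lipschitz constant of $f_R$ is $O(e^{2R})$. Also $f_R(\beta y)=f_R(y)+O(\|\beta-1\|)$ for $\beta\in G$ near $1$, as one sees by writing $u_s\beta$ as a lower triangular matrix times $u_{s'}$.

The average of $f$ over the arc is $\int_0^1f_R(X^{-1})\,ds+O(e^{-2(t-R)})$. So there are $\varepsilon=e^{-o(R)}$ and a regular $S$ on which $|f_R(X^{-1})|\ge\varepsilon$. Pigeonholing, we may assume that on $S$ the $G$-factor of $X^{-1}$ lies within a small multiple of $\varepsilon$ of a fixed $\gamma_0$, in the right-invariant metric.

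By Proposition 6, $\xi^{-1}$ meets $e^{3DR-o(R)}$ cubes of side $e^{-3R}$. For $\xi$ in these cubes and $\beta$ within a small multiple of $\varepsilon$ of $1$, we have $|f_R(\beta\gamma_0\phi(\xi))|\ge\varepsilon/2$. These points have $\mu$-measure $e^{-o(R)}$, contradicting the bound on $\|f_R\|_2$.

For circles, cut the circle into arcs of length about $1/Q$. Up to an error $O(\|f\|/Q)$, each may be replaced by a horocycle arc. Now use $a_tu_{s/Q}=a_{t-t_0}u_sa_{t_0}$ with $e^{2t_0}=Q$. This changes $\mathrm{ht}_N$ and $\delta_Q$ of the base point by factors $Q^{O(1)}$. ∎

Sections 5–8 prove Proposition 6. We may assume $D>0$. The Diophantine condition enters only through the next lemma.

**Lemma 7.** There is $C_*=C_*(M)$ with the following property. For fixed $\tau$ and $p>0$, put $P=e^{pR}$. Then $\delta_P(X^\tau)\ge P^{-C_*}$ outside a set of $s$ of measure $O(1/P)$.

*Proof.* Suppose $A$ violates the bound at time $T=t+\tau R$. Transport it backwards. Let $j$ be the first integer such that $\|A^\perp\|\ge1$ at time $T-j$, or put $j=T$ if there is none. Then $j\gg C_*\log P$, and $\|A\|\ll P$ at time $T-j$.

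During the last $j$ units of time, $A^\perp$ grows by a factor at most $e^{o(j)}$. When $j=T$ this uses $\|A^\perp\|_x\ge\delta_Q(x)=e^{-o(T)}$.

Take $N$ and $c$ from Lemma 5 for the summands of $\mathcal B^\perp$, and fix a small $\epsilon>0$. By (I1) and (2), the $(T-j)$-intervals starting at a point with $\mathrm{ht}_N>e^{\epsilon j}$ have total measure $\ll e^{-\epsilon j/2}$. On each other interval there are at most $(Pe^{\epsilon j})^{O(1)}$ candidates for $A$, by (1). Each fails to expand on a proportion $\ll e^{(\epsilon-c)j}$ of the interval. Sum over $j$, with $\epsilon$ small and then $C_*$ large. ∎

## 5. Entropy does not decrease

Fix a regular $S$ and rationals $\tau$ and $h>0$. Unprimed letters refer to time $\tau$ and primed letters to time $\tau+h$. Then
$$\phi'(\xi')=g\phi(\xi),\qquad g=\gamma'^{-1}a_{hR}\gamma,\qquad\|g\|=e^{hR+o(R)}.$$

Partition $G$ into cells of measure $\asymp1$ and of small fixed diameter in the right-invariant metric. Let $\Theta$ be the cell of $g$ and $\Theta'$ the cell of $g^{-1}$. Each takes at most $e^{2hR+o(R)}$ values.

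Discard the $T$-intervals in which $S$ has density less than $|S|/R$. A given value of $\Theta$ occupies a proportion at most $e^{-2hR+o(R)}$ of a $T$-interval. Therefore
$$\mathbb P(\Theta=\vartheta\mid\xi)\le e^{-2hR+o(R)}.\tag{3}$$
In particular $\operatorname{Ent}(\Theta\mid\xi)=\operatorname{Ent}\Theta=2h$.

*Copies* of $\Theta$ will always be conditionally independent given $\xi$. By (3), conditioning on additional copies changes no entropy. For the backward direction, define
$$\operatorname{def}(\tau,h,\mathbf r)=2h-\operatorname{Ent}(\Theta'\mid[\xi']_{\mathbf r})\ge0.$$
This is nondecreasing in $\mathbf r$.

Suppose $r_2\ge20h$, and let $\mathcal C=[\xi]_{\mathbf r-10h}$. For each value of $\mathcal C$, choose one of the points $\phi(\xi)$ that occur, and call it $y$. Write
$$\phi(\xi)=\beta(y+\zeta),\qquad\zeta\in\mathbb R^2\otimes H_y,\quad\beta\in\mathrm{GL}_2(\mathbb R),$$
with $\zeta$ and $\beta-1$ of size $O(e^{-10hR})$. Both $\xi$ and $\zeta$ are affine coordinates on the Grassmannian for the tautological plane. So, given $\mathcal C$, they are bi-Lipschitz functions of each other, and the same is true of $\bar\xi$ and $\bar\zeta$.

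Choose a representative $g_\Theta$ of each cell. It acts on $\zeta$ by its derivative at $y$.

**Lemma 8.** If $|\mathbf r'-\mathbf r|_\infty\le3h$, then
$$F(\tau+h,\mathbf r')\ge\operatorname{Ent}\big(\mathcal C,[g_\Theta\zeta]_{\mathbf r'}\mid\Theta\big)+\operatorname{def}(\tau,h,\mathbf r').$$

*Proof.* Take two samples with the same $([\xi']_{\mathbf r'},\Theta')$. Then $g_2^{-1}g_1$ is near $1$. The point $g_1^{-1}\phi'(\xi_2')$ is within $e^{-(r_2'-2h)R+o(R)}$ of $\phi(\xi_1)$, and
$$\phi(\xi_2)=(g_2^{-1}g_1)\,g_1^{-1}\phi'(\xi_2').$$
Injectivity of the flow box gives $\|g_2^{-1}g_1-1\|\le e^{-(r_2'-2h)R+o(R)}$. Hence $g_2g_1^{-1}\to1$.

The action is linear in period coordinates and respects the quotient $\zeta\mapsto\bar\zeta$. So $\xi_1$ and $\xi_2$ agree to precision $\mathbf r'-2h-o(1)$. Thus $([\xi']_{\mathbf r'},\Theta')$ determines $(\mathcal C,\Theta)$.

Moreover,
$$\phi'(\xi')=(g\beta g_\Theta^{-1})(g_\Theta y+g_\Theta\zeta),$$
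and the first factor is near $1$. Given $(\mathcal C,\Theta)$, the variables $\xi'$ and $g_\Theta\zeta$ are therefore again related by a bounded change of Grassmannian coordinates. So
$$\operatorname{Ent}([\xi']_{\mathbf r'},\Theta')\ge\operatorname{Ent}(\Theta,\mathcal C,[g_\Theta\zeta]_{\mathbf r'}).$$
Subtract $2h$ from both sides. ∎

Write $g_\Theta=o'a_{hR+o(R)}\,o$ with $o,o'$ rotations, and let $\sigma$ be the first row of $o$. By (3), for every arc $\mathcal J$ of directions,
$$\mathbb P(\sigma\in\mathcal J\mid\xi)\le e^{o(R)}\max(|\mathcal J|,e^{-2hR}).\tag{4}$$

### Generic position in higher rank

Assume in this subsection that the rank is at least two. Let $\Lambda$ be the diagonal element of $\operatorname{Lie}\mathbf L$ given by the Lyapunov exponents, and put $\mathsf d=\exp(hR\Lambda)$. The exponents of an associated bundle are its weights evaluated at $\Lambda$.

The coordinates $z_a$ on $\mathbb R^2\otimes H$ have exponents $\chi_a$. These are $\pm1\pm\lambda_i$ for the absolute coordinates, with distinct $\lambda_i\in(0,1)$, and $\pm1$ for the relative coordinates.

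By Lemma 4, no root of $\mathbf L$ vanishes on $\Lambda$. Let $\mathbf U$ be the subgroup expanded by conjugation by $\mathsf d$. Let $\mathbf P$ be the connected split solvable group generated by the diagonal torus and the contracted subgroup. Then $\mathbf{PU}$ is Zariski dense in $\mathbf L$.

**Lemma 9.**

(a) The cocycle matrix of $g_\Theta$ at $y$ equals $k'\mathsf dk$, where $k,k'\in\mathbf L$ are functions of $(\mathcal C,\Theta)$ of norm $e^{o(R)}$ w.h.p. The $G$-component of $k$ is $o$.

(b) Let $k_1,\dots,k_j$ come from copies of $\Theta$, and let $\Phi\neq0$ be a fixed polynomial function on $\mathbf L^j$. There is a fixed finite subset of $\mathbf P^j$ which w.h.p. contains an element $p$ with $|\Phi(p_1k_1,\dots,p_jk_j)|\ge e^{-o(R)}$.

*Proof.* We have $\mathrm{ht}_N(y)\le e^{o(R)}$ for every $N$. So (3) and Lemma 5 show that any vector in a pure bundle, chosen independently of $\Theta$ given $\xi$, grows by $e^{\lambda hR+o(R)}$ w.h.p. The upper bound holds in every associated bundle.

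(a) Apply this to the fundamental representations of $\mathrm{Sp}(\bar H)$. After a Cartan decomposition in that group, the matrix on $H$ becomes $\begin{pmatrix}d_0&0\\c&1\end{pmatrix}$, where the diagonal entries $d_i$ of $d_0$ agree with those of $\mathsf d$ up to factors $e^{o(R)}$.

The upper bound for the exterior powers of $H$ shows that all minors are at most $e^{o(R)}\prod_{d_i>1}d_i$. Start from the minor given by the expanding rows and columns. If $d_i>1$, replace row $i$ by a relative row. If $d_i<1$, add column $i$ and a relative row. This shows that the columns of $c$ satisfy $|c_i|\le e^{o(R)}\max(1,d_i)$.

Split $c=c^++c^-$ into its expanding and contracting columns. Then
$$\begin{pmatrix}d_0&0\\c&1\end{pmatrix}=\begin{pmatrix}1&0\\c^+d_0^{-1}&1\end{pmatrix}\begin{pmatrix}d_0&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\c^-&1\end{pmatrix},$$
which proves (a).

(b) By Lie's theorem, some finite linear combination $\Phi_0\ne0$ of left translates of $\Phi$ by $\mathbf P^j$ is an eigenfunction of $\mathbf P^j$. It suffices to bound $\Phi_0(k_1,\dots,k_j)$ from below.

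The function $\Phi_0$ lies in a tensor product of finite-dimensional right-invariant spaces $\mathcal W$. Each consists of functions with $\psi(pk)=\varpi(p)\psi(k)$ for a character $\varpi$. Such a function is determined by its restriction to $\mathbf U$, and $\psi(u\mathsf d)=\varpi(\mathsf d)\psi(\mathsf d^{-1}u\mathsf d)$.

So the top weight of $\mathcal W$ is $\varpi$, it is simple, and the other weight spaces span $\{\psi:\psi(1)=0\}$. Every nonzero invariant subspace contains a function with $\psi(1)\ne0$, so $\mathcal W$ is pure. For a unit vector $\psi$ we get, w.h.p.,
$$\varpi(\mathsf d)e^{-o(R)}\le\|k'\mathsf dk\,\psi\|\le\varpi(\mathsf d)e^{o(R)}\big(|\psi(k)|+e^{-cR}\big)$$
with $c>0$. Hence $|\psi(k)|\ge e^{-o(R)}$. This is uniform in $\psi$, so we may substitute $k_1,\dots,k_j$ one at a time. ∎

For $\mathbf u\in\mathbb R^D$ put $[z]_{\mathbf u}=([z_a]_{u_a})_a$ and
$$J(\mathbf u)=\operatorname{Ent}\big(\mathcal C,[k\zeta]_{\mathbf u}\mid\Theta\big).$$
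Identify a pair $\mathbf r'$ with the vector whose absolute entries are $r_1'$ and whose relative entries are $r_2'$. We consider only $|\mathbf u-\mathbf r|_\infty\le5h$. The function $J$ is submodular for coordinatewise maximum and minimum. By (3) and Lemmas 8 and 9(a),
$$J(\mathbf r')=F(\tau,\mathbf r'),\qquad F(\tau+h,\mathbf r')\ge J(\mathbf r'+h\chi)+\operatorname{def}(\tau,h,\mathbf r').\tag{5}$$

Call $\mathbf u$ *admissible* if the filtration $\mathcal F^u=\operatorname{span}\{z_a:u_a\ge u\}$ is invariant under $\mathbf P$ and $\mathrm{GL}(V_0)$. The vectors $\mathbf r'$ and $\mathbf r'+h\chi$ are admissible. So are maxima and minima of admissible vectors.

**Lemma 10.** For admissible $\mathbf u$ there is a random pair $\rho_1\ge\rho_2$ of entries of $\mathbf u$ such that
$$J(\mathbf u)\ge\mathbb EF(\tau,\rho_1,\rho_2),$$
$$D_1\mathbb P(\rho_1\ge u)+D_2\mathbb P(\rho_2\ge u)=\#\{a:u_a\ge u\}\quad\text{for all }u.$$
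Moreover, $\rho_1$ is at least the smallest absolute entry, and $\rho_2$ is at most the largest relative entry. The law of the chosen indices depends only on the ordering of the entries. If $D_2=0$, then $\rho_2$ is omitted.

*Proof.* A filtration of the space of linear forms prescribes a quantization: choose an adapted basis, and record each form to the precision given by its level. Adapted bases that have norm $e^{o(R)}$, together with their inverses, give the same entropy. Any two filtrations have a common adapted basis. So, when the bases involved obey these bounds, replacing two filtrations by their levelwise sum and intersection does not increase the total entropy.

Start with the $2^j$ filtrations $\mathcal F\circ k_i$ given by $2^j$ copies of $\Theta$. Pair them, and replace each pair by its sum and its intersection. Then pair sums with sums and intersections with intersections. Continue for $j$ rounds, always pairing the same expression in disjoint sets of variables. The result is one filtration $\mathcal F_\omega$ for each word $\omega\in\{+,\cap\}^j$.

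First carry out this linear algebra over the function field of $\mathbf L^{2^j}$. Let $\Phi$ be the product of all denominators in the chosen bases and the numerators of their determinants. Replacing $k_i$ by $p_ik_i$ leaves the starting filtrations unchanged. So Lemma 9(b) supplies the required bounds on all the bases. Hence $J(\mathbf u)$ is at least the average entropy of the $\mathcal F_\omega$.

For a random infinite word and fixed $u$, the generic dimension of $\mathcal F^u_\omega$ is a bounded integer-valued martingale. It is therefore eventually constant. A step leaves the dimension unchanged only when the two paired subspaces agree generically. They depend on disjoint variables, so the subspace is then constant.

By equivariance, such a constant subspace is $\mathbf L$-invariant. It is also $\mathrm{GL}(V_0)$-invariant, since that group normalizes $\mathbf L$ and fixes $\mathcal F$. The only such subspaces are $0$, the span of the absolute forms, and the whole space.

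So the limiting filtration is that of a pair $(\rho_1,\rho_2)$, and its entropy is $F(\tau,\rho_1,\rho_2)$. Letting $j\to\infty$ gives the inequality. The martingale property gives the identity. The bounds on $\rho_i$ hold because sums and intersections preserve the properties of containing, or of being contained in, the span of the absolute forms. ∎

### Consequences

**Proposition 11.** There is a finitely supported random vector $Z\in[-2,2]^2$ of mean zero such that, if $r_2\ge20h$ and $r_1-r_2\ge20h$,
$$F(\tau+h,\mathbf r)\ge\mathbb EF(\tau,\mathbf r+hZ)+\operatorname{def}(\tau,h,\mathbf r).\tag{6}$$

(i) In rank one, $Z=\pm(1,1)$, and the condition on $r_1-r_2$ is unnecessary.

(ii) In higher rank, $Z$ is not supported on a line.

(iii) In higher rank with $D_2>0$, (6) also holds for $r_1=r_2\ge20h$, with a different vector $Z'$. It satisfies $Z_1'\ge Z_2'$, $D_1\mathbb EZ_1'+D_2\mathbb EZ_2'=0$ and $\mathbb EZ_2'<0$.

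*Proof.* In rank one the cocycle on $H$ is trivial. So $[g_\Theta\zeta]_{\mathbf r}$ records $\zeta$ to precision $\mathbf r-h$ and $\sigma\zeta$ to precision $\mathbf r+h$. By (4), two copies together determine $[\zeta]_{\mathbf r+h}$. Submodularity and Lemma 8 give (6).

In higher rank, apply (5) and Lemma 10 to $\mathbf r+h\chi$. If $r_1-r_2\ge20h$, all absolute entries exceed all relative entries. So $Z_1$ is uniform on the numbers $\pm1\pm\lambda_i$, and $Z_2$ is uniform on $\pm1$. When $D_2=0$, $F$ does not depend on $r_2$, and we take $Z_2$ to be a random sign. Since $|Z_2|$ is constant and $|Z_1|$ is not, (ii) follows.

If $r_1=r_2$, the largest entry exceeds every relative entry. So $Z_1'>Z_2'$ with positive probability. With the identity in Lemma 10 and $\sum_a\chi_a=0$, this gives (iii). ∎

**Corollary 12.** $F$ is nondecreasing in $\tau$. The locally uniform limit $F_*=\lim_{\tau\to-\infty}F(\tau,\cdot)$ satisfies $F_*(\mathbf r)\ge\mathbb EF_*(\mathbf r+hZ)$ in the ranges above, and likewise for $Z'$. For all fixed $h$ and $\mathbf r$,
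$$\operatorname{def}(\tau,h,\mathbf r)\to0\quad\text{as }\tau\to-\infty.\tag{7}$$

*Proof.* For $r_1>r_2>0$ and small $h$, apply (6) $j$ times with step $h/j$. The law of large numbers gives $F(\tau+h,\mathbf r)\ge F(\tau,\mathbf r)$. This extends to all $\mathbf r$ by continuity, and (6) passes to the limit.

Let $\Delta$ be the upper limit in (7). The defect is monotone in the scale, so $F_*(\mathbf r')\ge\mathbb EF_*(\mathbf r'+hZ)+\Delta$ for all $\mathbf r'\ge\mathbf r$ in the range of (6). Start far inside this region and iterate $j$ times. Since $F_*$ is Lipschitz, $j\Delta=O(h\sqrt j)$. Hence $\Delta=0$. ∎

## 6. The closing lemma

**Proposition 13.** There is $\alpha_0=\alpha_0(M)>0$ such that every regular set satisfies $F_*(r,0)\ge\alpha_0r$ for all $r$.

*Proof.* Fix a rational $h>0$ and a large constant $L=L(M)$. Put
$$\mathcal K=([\bar\xi]_{Lh},[\bar\xi']_{Lh}).$$
Trivialize $\mathcal B_{\mathbb Z}$ over the two flow boxes. Transport along $g$ is then an integer matrix $\Pi$ of norm at most $e^{C_0hR}$. Here and below, the $C_i$ depend on $M$ but not on $L$.

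Let $e$ be the invariant section $e_y$ of $I$ in higher rank. In rank one, let it be the section of $I$ that restricts to $\ell$ on $V_0$. On a transversal, $e$ has norm $\asymp1$ and is a Lipschitz function of $\bar\xi$ alone. Also $\Pi e(\xi)=e(\xi')$. So two samples with the same $\mathcal K$ satisfy
$$\|(\Pi_2-\Pi_1)e(\xi_1)\|\ll e^{(C_0-L)hR}.$$

Fix the first sample and vary the second. For large $L$, Cramer's rule shows that the rows of the integer matrices $\Pi_2-\Pi_1$ cannot span. It also provides a nonzero integer vector $A$ in their common kernel, with $\|A\|\le e^{C_1hR}$. Thus **both $A$ and $A'=\Pi A$ are functions of $\mathcal K$.**

Let $b=\|A^\perp\|$ at $\phi(\xi)$ and $b'=\|A'^\perp\|$ at $\phi'(\xi')$. By Lemma 7 and the distortion bound, $b,b'\ge e^{-C_2hR}$ w.h.p. Choose $L$ so large that moving the base points by $e^{-(L-3)hR}$ then changes $b$ and $b'$ by bounded factors.

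Consider the event $b'\le b$. Given $\mathcal K$ and $[\xi]_{Lh}$, replace $\phi(\xi)$ by a fixed occurring point of its cube, and replace $g$ by any element of its cell. The event then says that a fixed nonzero vector of $\mathcal B^\perp$ grows by at most a bounded factor. By Lemma 5, this confines $\Theta$ to $e^{(2-c)hR+o(R)}$ values, where $c=c(M)>0$. Therefore
$$2h-\operatorname{Ent}\mathcal K\le\operatorname{Ent}(\Theta\mid\mathcal K,[\xi]_{Lh})\le2h-ch\lim\mathbb P(b'\le b).$$
The same argument, applied to $g^{-1}$ and $A'$, gives
$$2h-\operatorname{def}(\tau,h,(Lh,Lh))-\operatorname{Ent}\mathcal K\le2h-ch\lim\mathbb P(b\le b').$$

Adding the two gives $ch\le2\operatorname{Ent}\mathcal K+\operatorname{def}(\tau,h,(Lh,Lh))$. Let $\tau\to-\infty$ and use (7). We obtain $ch\le4F_*(Lh,0)$. ∎

## 7. Full dimension in rank at least two

**Lemma 14.** If $F_*$ is differentiable at $\mathbf r$ and $r_1>r_2>0$, then $\partial_1F_*(\mathbf r)\in\{0,D_1\}$.

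*Proof.* Write $\partial_1F_*(\mathbf r)=\alpha D_1$ and fix $\epsilon>0$. Choose $h$ small and then $\tau$ very negative. We can arrange that, within distance $5h$ of $\mathbf r$, both $F(\tau,\cdot)$ and $F(\tau+h,\cdot)$ are within $\epsilon h$ of the affine function $\mathcal A$ tangent to $F_*$.

Extend $\mathcal A$ to vectors $\mathbf u$ by evaluating it at the means of the absolute and of the relative entries. Lemma 10 gives
$$J(\mathbf u)\ge\mathcal A(\mathbf u)-\epsilon h\quad\text{for admissible }\mathbf u.\tag{8}$$
This also holds for every subset of $S$ of probability bounded below, because $S$ is regular.

Call an admissible $\mathbf u$ *tight* if $J(\mathbf u)\le\mathcal A(\mathbf u)+O(\epsilon h)$. By (5), the vectors $\mathbf r'$ and $\mathbf r'+h\chi$ are tight. By (8) and submodularity, maxima and minima of tight vectors are tight.

Order the absolute exponents as $\chi_1>\dots>\chi_{2d}$, where $d=\dim\bar H$. Let $w$ be $h$ times their smallest gap. Truncate $(r_1-h\chi_{i+1},r_2)+h\chi$ from below by $\mathbf r$ and from above by $(r_1+w,r_2)$. This shows that raising the first $i$ entries of $\mathbf r$ by $w$ gives a tight vector.

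Take $\Theta_1=\Theta$ and two further copies, with directions $\sigma_1,\sigma_2,\sigma_3$. Put
$$\eta(Y)=w^{-1}\operatorname{Ent}\big([Y]_{r_1+w}\mid[\xi]_{\mathbf r},\Theta_1,\Theta_2,\Theta_3\big).$$
View $\bar\zeta$ as a $2\times d$ matrix. Let $v\in\mathbb R^2$ be its image under the first row of the $\mathrm{Sp}$-component of $k_1$. The first coordinate of $k_1\zeta$ is $\sigma_1v$. By (I5), the first $d$ absolute coordinates of $k_j\zeta$ are equivalent to $\sigma_j\bar\zeta$. So, up to errors $O(\epsilon)$,
$$\eta(\sigma_1v)=\alpha,\qquad\eta(\sigma_j\bar\zeta)=d\alpha,\qquad\eta(\bar\zeta)=2d\alpha.$$

**An upper bound.** By (4), $\sigma_2\bar\zeta$ and $\sigma_3\bar\zeta$ determine $\bar\zeta$. By symmetry, $\eta(\sigma_2\bar\zeta\mid v)\ge\frac12\eta(\bar\zeta\mid v)$. Also $\eta(\sigma_2\bar\zeta)\ge\eta(\sigma_2v)+\eta(\sigma_2\bar\zeta\mid v)$. Hence
$$\eta(\sigma_2v)\le\tfrac12\eta(v)+O(\epsilon).\tag{9}$$

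**A lower bound.** We use the argument of Marstrand and Kaufman. Let $\nu$ be the law of $v$ given $([\xi]_{\mathbf r},\Theta_1)$. For $\theta\in[0,1]$, define $p(\theta)$ by
$$\nu\big(B(v,e^{-(r_1+\theta w)R})\big)=e^{-p(\theta)wR},$$
and put $q=1-p(1)/2$. Then $\bar q:=\lim\mathbb Eq=1-\eta(v)/2$. W.h.p.,
$$p(\theta)\ge2\alpha\theta-O(\epsilon),\qquad p(\theta)\ge2\theta-2q-O(\epsilon).$$

The second inequality follows by counting small squares inside a larger square. If the first failed on an event of probability bounded below, $v$ would meet too few cubes on that event. This would contradict (8) for the admissible vector obtained from $\mathbf r$ by raising the two entries corresponding to $v$ by $\theta w$. Since $p$ is monotone, finitely many $\theta$ suffice for both inequalities.

Combining them with weights $(1+\alpha)/2$ and $(1-\alpha)/2$ gives
$$p(\theta)+1-\theta\ge1-(1-\alpha)q-O(\epsilon).$$

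By (4), a point $v'$ at distance $e^{-(r_1+\theta w)R}$ from $v$ satisfies $|\sigma_2(v'-v)|\ll e^{-(r_1+w)R}$ with probability at most $e^{-(1-\theta)wR+o(R)}$ over $\sigma_2$. Sum over dyadic annuli and apply Markov's inequality. W.h.p. the strip of such $v'$ has $\nu$-mass at most $\exp(-(1-(1-\alpha)q-O(\epsilon))wR)$.

The mutual information of $\Theta_2$ and $(\xi,\Theta_1)$ is $o(R)$. So these strip masses may be used to compute $\eta(\sigma_2v)$, and
$$\eta(\sigma_2v)\ge1-(1-\alpha)\bar q-O(\epsilon).$$

With (9), this gives $\alpha\bar q=O(\epsilon)$. But $\eta(v)\le\eta(\sigma_1v)+1$, so $\bar q\ge(1-\alpha)/2-O(\epsilon)$. Thus $\alpha(1-\alpha)=O(\epsilon)$ for every $\epsilon>0$. ∎

*Proof of Proposition 6 in rank at least two.*

**Step 1.** $F_*$ is differentiable at every interior point where a smooth function touches it from below.

Subtract the smooth function and take any blow-up limit $\Gamma$. Then $\Gamma\ge0$, $\Gamma(0)=0$, and $\Gamma(z)\ge\mathbb E\Gamma(z+hZ)$ for all $z$ and all $h>0$. So $\Gamma$ vanishes on the convex cone generated by the support of $Z$. This cone is the whole plane, because $Z$ has mean zero and is not supported on a line.

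**Step 2.** $\partial_1F_*=D_1$ almost everywhere.

Otherwise, by Lemma 14, $\partial_1F_*(a,b)=0$ for some $a>b>0$. Fix $0<\beta<\min(\alpha_0,D_1)$. On $[a,\infty)$, the function $F_*(r,b)-\beta r$ drops below its initial value, and it tends to infinity by Proposition 13. So for large $K$ the function
$$F_*(r_1,r_2)-\beta r_1+K(r_2-b)^2$$
has an interior local minimum. By Step 1, $F_*$ is differentiable there, with $\partial_1F_*=\beta$. This contradicts Lemma 14.

**Step 3.** We now have $F_*(r_1,r_2)=D_1r_1+\psi(r_2)$ with $\psi(0)=0$. If $D_2>0$, apply Proposition 11(iii) at a point $r$ where $\psi$ is differentiable, and let $h\to0$:
$$0\ge D_1\mathbb EZ_1'+\psi'(r)\mathbb EZ_2'=(\psi'(r)-D_2)\,\mathbb EZ_2'.$$
Hence $\psi'\ge D_2$ almost everywhere. So $Dr\ge F(\tau,r,r)\ge F_*(r,r)\ge Dr$. ∎

## 8. Full dimension in rank one

Here $H=V_0=\mathbb R^m$ is a trivial bundle, $\xi$ is a $2\times m$ matrix, and $\phi(\xi)=y_0+\xi$. Abbreviate $F(\tau,r,r)$ to $F(\tau,r)$.

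By Proposition 11(i), $F_*(r)$ is concave. So $F_*(r)\ge2\beta r$, where $2\beta=\lim_{r\to\infty}F_*(r)/r$. We must show that $\beta\ge m$.

Choose integers $\tau_j\to-\infty$ rapidly. Replace $(t,R)$ by $(t+\tau_jR,jR)$, where $j\to\infty$ slowly with $n$. This preserves (2) and regularity, and arranges that
$$F(0,1)=2\beta,\qquad F(\tfrac12,\tfrac12)=\beta.$$
Take $\tau=0$ and $h=\frac12$, and let $\nu$ be the law of $\xi$.

**Non-concentration.** For each $\epsilon>0$ there is $c>0$ such that
$$\sup_{|\ell|=1,\ z\in\mathbb R^2}\nu\{|\xi\ell-z|\le e^{-\epsilon R}\}\le e^{-cR}.\tag{10}$$
Otherwise some sequence $\ell$ and some regular subset would have $F(0,\epsilon,0)=0$. This contradicts Corollary 12 and Proposition 13.

**Small projections.** Take two samples with the same $([\xi']_r,\Theta')$, where now we assume only $r>h$. We have exactly
$$g_1^{-1}\phi'(\xi_2')=\phi\big(\xi_1+g_1^{-1}(\xi_2'-\xi_1')\big).$$
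Injectivity of the flow box gives $g_1=g_2$ and $\xi_2-\xi_1=g_1^{-1}(\xi_2'-\xi_1')$. So $([\xi']_r,\Theta')$ determines $(\Theta,[\sigma\xi]_{r+h})$. Letting $r\downarrow\frac12$, we get $\operatorname{Ent}([\sigma\xi]_1\mid\Theta)\le\beta$.

Rotate $\sigma$ by an independent uniform angle in $[0,e^{-R}]$. By (3) and (4), its law given $\xi$ now has density at most $e^{o(R)}$, and
$$\operatorname{Ent}([\sigma\xi]_1\mid\sigma)\le\beta.\tag{11}$$

**Sums stay small.** Round all vectors in $H$ to precision $e^{-R}$. Put $v=\sigma\xi$ and fix an integer $q$. Let $\xi_1,\dots,\xi_q$ be conditionally independent copies of $\xi$ given $(\sigma,v)$. For each $i$, draw $\sigma_i,\sigma_i'$ independently from the law of $\sigma$ given $\xi=\xi_i$.

Let $b_i$ be the multiple of $\sigma_i$ for which $\sigma+b_i$ is parallel to $\sigma_i'$. Put $y_i=b_i\xi_i$ and $Y=\sum_iy_i$.

W.h.p. all angles between the lines spanned by these directions exceed $e^{-o(R)}$, and we work on this event. There $|b_i|=e^{o(R)}$, and a change of variables shows that $(b_1,\dots,b_q)$ has density at most $e^{o(R)}$ on $\mathbb R^{2q}$.

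Let $\eta$ denote $\operatorname{Ent}$ at precision $e^{-R}$, conditional on all the directions. By (11), each of $\eta(v)$, $\eta(y_i)$ and $\eta(v+y_i)$ is at most $\beta$. The pair $(v,y_i)$ is equivalent to $\xi_i$, which has entropy $2\beta$. By conditional independence and the density bounds,
$$\eta(v)=\eta(y_i)=\beta,\qquad\eta(v,y_1,\dots,y_j)=(j+1)\beta.\tag{12}$$

We now follow Kaimanovich and Vershik. Let $S_j=v+y_1+\dots+y_j$. Each of $(S_{j-1},y_j)$ and $(v+y_j,y_1,\dots,y_{j-1})$ determines $S_j$, and together they determine $(v,y_1,\dots,y_j)$. Submodularity and (12) give $\eta(S_j)\le\eta(S_{j-1})$. Therefore
$$\eta(Y)=\eta(S_q\mid v)\le\beta.\tag{13}$$

**Sums become large.** Let $\mathbb P'$ be the law with the same directions, but with the $\xi_i$ drawn independently from $\nu$.

Given the directions, consider the mean relative entropy of the true law of $(y_i)_i$ with respect to its law under $\mathbb P'$. It is the sum of two terms. The first is the total correlation of the $y_i$, which is $o(R)$ by (12). The second is at most the sum over $i$ of the mutual information of $\xi_i$ with the directions, which is $o(R)$ by the density bounds. So this relative entropy is $o(R)$.

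Let $\rho(Y)$ be the $\mathbb P'$-probability of the value $Y$, given the directions. By the standard Fourier bound for collision probabilities,
$$\mathbb E'\rho(Y)\ll e^{-mR}\int_{|\ell|\le e^R}\mathbb E'\prod_{i=1}^q|\hat\nu(b_i\otimes\ell)|^2\,d\ell.$$
For $K\ge1$ and $|\ell|\ge e^{\epsilon R}$, a Fejér kernel and (10) give
$$\int_{|b|\le K}|\hat\nu(b\otimes\ell)|^2\,db\ll K^2e^{-cR}.$$
Taking $q>m/c$, we obtain $\mathbb E'\rho(Y)\le e^{-(1-\epsilon)mR+o(R)}$.

Thus $\rho(Y)\le e^{-(1-2\epsilon)mR}$ outside an event of exponentially small $\mathbb P'$-probability. The relative entropy is $o(R)$, so this bound holds w.h.p. for the true law. For the same reason,
$$\eta(Y)=\lim R^{-1}\,\mathbb E[-\log\rho(Y)]\ge(1-2\epsilon)m.$$
With (13), and since $\epsilon$ is arbitrary, $\beta\ge m$. This completes the proofs of Proposition 6 and Theorem 1. ∎

## 9. Proofs of the corollaries

*Proof of Corollary 2.* A point with dense orbit in $M$ lies outside $N$ and outside every $\mathcal E_Q$. So Theorem 1 applies with some $Q=Q(t)\to\infty$.

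If the periods are algebraic up to scale, the map $A\mapsto A^\perp$ has algebraic coefficients. Liouville's inequality then gives $\delta_Q(x)\gg_xQ^{-O_x(1)}$, so we may take $Q=e^{c_xt}$. This proves the equidistribution statements.

For counting we follow Eskin and Masur [EMa]. Let $\Psi(y)$ count the oriented saddle connections, or cylinders, with holonomy in the triangle $\{|v_1|\le v_2\le1\}$. Elementary geometry gives
$$\mathcal N(x,e^t)\le\frac1{2\arctan e^{-2t}}\int_0^{2\pi}\Psi(a_to_\theta x)\,d\theta\le\mathcal N\big(x,e^t\sqrt{1+e^{-4t}}\big).\tag{14}$$
By [EMa, §5], $\Psi$ is bounded in $L^{3/2}$ for $\mu$ and, uniformly in $t$, for the circle measures.

Fix $P\ge2$. By (1), the set $\{\mathrm{ht}\le P\}$ lies well inside a union of $P^{O(1)}$ translates of flow boxes by elements of norm $P^{O(1)}$. In each translate, saddle connections and cylinders of bounded length have homology classes that are integer vectors of size $P^{O(1)}$. Consider the hypersurfaces where:

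* the nonzero holonomy of such a class lies on a side of the triangle; or
* two such classes, not identically parallel, become parallel.

Off these hypersurfaces $\Psi$ is locally constant. Indeed, a new short saddle connection or cylinder can arise only from a chain of parallel saddle connections, and identically parallel chains persist.

Each hypersurface is defined by a polynomial of degree at most two in period coordinates, of norm between $P^{-O(1)}$ and $P^{O(1)}$. The lower bound is Liouville's inequality, since $V$ is defined over a number field. By the sublevel-set estimate for polynomials, the $P^{-C'}$-neighbourhoods of these hypersurfaces have total measure $O(1/P)$ when $C'$ is large. Also $\mu(\mathrm{ht}>P)\ll1/P$.

So there is a cutoff $0\le\varphi\le1$ with $\mu(1-\varphi)\ll1/P$ and $\|\varphi\|,\|\varphi\Psi\|\le P^{O(1)}$. Apply Theorem 1 to $\varphi$ and $\varphi\Psi$, and Hölder's inequality to $(1-\varphi)\Psi$. The circle average of $\Psi$ then differs from $\mu(\Psi)$ by
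$$\ll_xP^{O(1)}Q^{-\kappa}+\big(P^{-1}+P^{O(1)}Q^{-\kappa}\big)^{1/3}.$$
Take $P$ to be a small power of $Q$. Then (14) gives both counting statements, with $c_M=\pi\mu(\Psi)$ for oriented counts. ∎

*Proof of Corollary 3.* The closed invariant set $N\cup\mathcal E_Q$ is $\mu_{M'}$-null by ergodicity. Integrate the arc averages against $\mu_{M'}$, let $t\to\infty$, and apply Theorem 1 and bounded convergence.

In $\mathcal H(2)$, a nonzero integral multiple of $e_y$ is a traceless element of the order acting by real multiplication [Mc]. So a Teichmüller curve of discriminant $\mathsf D$ meets $\mathcal E_Q$ only if $Q\gg\sqrt{\mathsf D}$. Only finitely many such curves lie in $N$. ∎
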